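# Smale's 17th problem over the reals: square systems can be solved in polynomial time with high probability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time algorithm that finds a real approximate zero of a Kostlan–Shub–Smale system of $n$ equations in $n+1$ homogeneous variables. It succeeds with probability tending to one, uniformly in the degrees. This was known only when some degree is at least $(n+1)^2$. For smaller degrees, even for quadrics, the best algorithm had to discard order $\sqrt{n\log n}$ equations. The main tool is a Hardy inequality on the variety cut out by part of the system.

## 1. Introduction

Let $F=(F_1,\dots,F_n)$ consist of independent *Kostlan polynomials*
$$F_i(x)=\sum_{|\alpha|=d_i}(d_i!/\alpha!)^{1/2}g_{i,\alpha}\,x^\alpha ,\qquad x\in\mathbb R^{n+1},$$
with independent real standard normal $g_{i,\alpha}$. Thus $\mathbb EF_i(x)F_i(y)=\langle x,y\rangle^{d_i}$. Let $N=\sum_i\binom{n+d_i}{n}$ be the input size and $\mathbb S$ the unit sphere.

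Edelman and Kostlan [EK] single out this model as the natural one. On average it has $\sqrt{d_1\cdots d_n}$ real projective zeros ([EK, §7.2], [SS]). Can one of them be found efficiently?

Over $\mathbb C$ this is Smale's 17th problem [Sm]. It was solved by Beltrán–Pardo [BP], Bürgisser–Cucker [BC] and Lairez [La] using homotopy continuation. Smale also raised the real version, as a more difficult problem. Those methods do not apply to it, since real zeros collide and disappear along a homotopy.

As usual, a point $x\in\mathbb S$ is an *approximate zero* if its projective Newton iterates satisfy $|x_l-z|\le 2^{1-2^l}|x-z|$ for some real zero $z\in\mathbb S$. We count real arithmetic operations, comparisons, square roots and draws of standard normal variables. An algorithm *solves* $F$ if it returns an approximate zero or correctly reports that there is no real zero.

**Previous results.** Assume all $d_i\ge2$. Subag [Su1] proved that a real zero exists with probability $1-O(n^{-1/2})$. The best algorithms are due to Montanari and Subag [MS, Theorem 1]; see also the survey [Su2, §5.1]. In polynomial time they solve:

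1. underdetermined systems of $n-C\sqrt{n\log n}$ equations of degree less than $(n+1)^2$, with probability $1-Ce^{-n/C}$;
2. square systems with $\max d_i\ge (n+1)^2$, with probability $1-(\max d_i)^{-n-1}$;
3. square systems with $n$ bounded, with any prescribed probability $1-\delta$.

The square case with large $n$ and $\max d_i<(n+1)^2$ was left open. It includes every fixed degree.

**Theorem 1.** *There are an absolute constant $C$ and a randomized algorithm with the following property. For all $n\ge2$ and all degrees $d_i\ge2$, it performs at most $N^C$ operations and returns a real approximate zero of $F$ with probability at least $1-C/\sqrt{\log n}$.*

The probability is over $F$ and the algorithm's random draws.

**Corollary 2.** *For each $\delta>0$ there is a randomized algorithm that, for all $n\ge1$ and all degrees, solves $F$ with probability at least $1-\delta$ in $C(\delta)N^C$ operations. The exponent is absolute.*

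In the open range we prove more: one can sample from the Gibbs measure at inverse-polynomial temperature. Write $\mathbb P$ for the law of $F$ and $dx$ for the uniform probability measure on $\mathbb S$.

**Theorem 3.** *Let $2\le d_i<(n+1)^2$ and $\varepsilon=n^{-12}$. In $N^C$ operations one can produce $x\in\mathbb S$ such that the law of $(F,x)$ is within total variation distance $C/\sqrt{\log n}$ of the probability measure proportional to $e^{-|F(x)|^2/2\varepsilon^2}\,\mathbb P(dF)\,dx$.*

This settles the real problem in the high-probability formulation of [MS], with a randomized algorithm. We do not obtain an algorithm that is always correct and has polynomial expected time. The constants are very large and we have not optimized them.

**Method.** The algorithm imposes the equations one at a time, using a Metropolis walk and rejection. When $k$ equations remain, the walk must travel a long way along a $k$-dimensional variety.

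The obstacle is the drift of the walk, essentially the mean curvature. For bounded degrees, a pointwise bound on it suffices only when $k\gg\sqrt n$. However, the drift lies mostly along the small singular directions of the Jacobian, and these directions change quickly along the variety. The Hardy inequality of §4 says that a slowly varying vector field cannot stay aligned with them. In §5 we deduce that the walk travels farther than the radius of curvature by any fixed power of $k$. This suffices to handle all but about $\sqrt{\log n}$ equations, and the rest are handled by rejection.

Several ideas are borrowed. The variational treatment of the drift is in the spirit of Kipnis–Varadhan [KV]. The test function in §4 comes from the classical characteristic flow for resolvents under Dyson Brownian motion. Stage 1 in §8 is analysed like annealed importance sampling [Ne]. Using a Markov chain without proving that it mixes is a theme of [LMRRW, HMRW].

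## 2. Planted measures

From now on $2\le d_1\le\dots\le d_n<(n+1)^2$, and $n$ exceeds an absolute constant. The symbol $\lesssim$ hides constants depending only on fixed exponents.

For $s\in(0,\infty]$ put $w_s(y)=(1+s^{-2})^{1/2}e^{-y^2/2s^2}$, so that $w_\infty=1$. For *widths* $\sigma\in[\varepsilon,\infty]^n$ define the probability measure
$$\pi_\sigma=w(F,x)\,\mathbb P(dF)\,dx,\qquad w(F,x)=\prod_i w_{\sigma_i}(F_i(x)).$$
The measure in Theorem 3 is $\pi_*:=\pi_{(\varepsilon,\dots,\varepsilon)}$.

For fixed $x\in\mathbb S$ and $v\perp x$,
$$F_i(x+v)=\sum_l\binom{d_i}{l}^{1/2}F_{i,l}(v),\tag{2.1}$$
where under $\mathbb P$ the $F_{i,l}$ are independent Kostlan polynomials of degree $l$ on $x^\perp$. Under $\pi_\sigma$ the point $x$ is uniform. Given $x$, the same description holds, except that the constant term $F_i(x)$ has variance $\sigma_i^2/(1+\sigma_i^2)$.

If $X,X'$ are standard normals with correlation $c$, a Gaussian integral gives
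$$\mathbb E\,w_s(X)w_{s'}(X')=(1-\alpha\alpha'c^2)^{-1/2}=\sum_{l\ge0}\omega_l(\alpha\alpha'c^2)^l.\tag{2.2}$$
Here $\alpha=(1+s^2)^{-1}$, $\alpha'=(1+s'^2)^{-1}$, and $\omega_l=4^{-l}\binom{2l}l\le\min(1,l^{-1/2})$.

Let $\Lambda$ be the supremum on the unit ball of the norms of $F$, $F'$ and $F''$. Kellogg's inequality $|F_i'|\le d_i\sup_{\mathbb S}|F_i|$ and a $1/(2d_i)$-net show that $\sup_{\mathbb S}|F_i|$ has $L^r$ norm $\lesssim\sqrt{n\log n}$. Hence $\|\Lambda\|_r\lesssim n^6$ under $\mathbb P$. The same holds under every $\pi_\sigma$, because $\Lambda$ is convex in $F$ and planting decreases the covariance.

**Theorem 3 implies Theorem 1 and Corollary 2.** Under $\pi_*$, with probability $1-O(n^{-1/2})$, we have $|F(x)|\le n^{-11}$ and $\Lambda\le n^7$, and the Gaussian matrix $F'(x)|_{x^\perp}$ has least singular value at least $1/n$ [Ed].

Kantorovich's theorem then gives a zero $z$ with $|z-x|\le2n^{-10}$. Within distance $4n^{-10}$ of $x$ the least singular value is at least $1/(2n)$. So, by Taylor's formula, a Newton step from such a point $y$ ends within $O(n^8|y-z|^2)$ of $z$. Thus $x$ is an approximate zero.

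Degrees $d_n\ge(n+1)^2$ are covered by item 2 above and [Su1]. For the corollary, restrict to the common kernel of the linear equations, which leaves a Kostlan system. Then use Theorem 1 for large $n$ and item 3 for bounded $n$. ∎

## 3. Calculus on the partial solution variety

### 3.1. Setup

Fix $0\le m<n$ and put
$$k=n-m,\qquad \theta_i=d_i-1,\qquad \theta=\theta_m,\qquad \nu=\sum_{i\le m}\theta_i,$$
with $\theta=\nu=1$ if $m=0$. Call the widths *$m$-admissible* if
$$\sigma_i=\varepsilon\ \ (i\le m),\qquad \sum_{i>m}d_i/\sigma_i^2\le\nu/k.\tag{3.1}$$
In §§3–5 the widths are $m$-admissible, and $\mathbb E$ and $\|\cdot\|_r$ refer to $\pi_\sigma$. For matrices and tensors, $\|\cdot\|$ is the norm as a multilinear form and $\|\cdot\|_{\rm F}$ is the Frobenius norm.

Let $\partial=\nu^{-1/2}\nabla$, where $\nabla$ is the covariant derivative on $\mathbb S$. Put
$$f=\big(\nu F_i/\sqrt{d_i\theta_i}\big)_{i\le m},\qquad A=\partial f:x^\perp\to\mathbb R^m,\qquad Q=\partial^2f .$$
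By (2.1), the rows of $A$ are $\sqrt{\nu/\theta_i}\,g_i$ with independent standard Gaussian vectors $g_i$.

We have $\nabla^2F_i=F_i''-d_iF_iI$ on $x^\perp$. So the components $Q^i$ are independent centered Gaussians, independent of $A$, and
$$\mathbb E\,Q^i(u,v)Q^i(u',v')=\langle u,u'\rangle\langle v,v'\rangle+\langle u,v'\rangle\langle v,u'\rangle+c_i\langle u,v\rangle\langle u',v'\rangle\tag{3.2}$$
with $0\le c_i\le2\varepsilon^2$. In particular, the covariance operator of $Q$ has norm at most 3.

Differentiating once more gives, for $e\in\ker A$,
$$(\partial_eQ)^i(u,v)=\Gamma^i(e,u,v)-\frac{\theta_i}\nu\big(\langle e,u\rangle (Av)_i+\langle e,v\rangle (Au)_i\big).\tag{3.3}$$
Here $\Gamma$ is centered Gaussian, independent of $A$, with covariance operator of norm at most $6\theta/\nu$.

Let $K$ be the projection onto $\ker A$, and let $e_1,\dots,e_k$ be an orthonormal basis of $\ker A$. Write
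$$\partial_a=\partial_{e_a},\qquad Q_a=Q(e_a,\cdot),\qquad |Du|^2=\frac1k\sum_{a=1}^k|\partial_au|^2 .$$

By Sard's theorem and the coarea formula, almost every $x$ lies on a regular level set of $f$. We call these compact manifolds *leaves*. A *field* is a measurable function of $(F,x)$ that is Lipschitz along almost every leaf.

Put $b=\operatorname{div}K+K\partial\log w$, with the divergence taken using $\partial$. For a field $v\in x^\perp$, the vector $Kv$ is tangent to the leaves. Integrating by parts on each leaf against the conditional measure gives
$$\mathbb E\Big[\sum_a\langle e_a,\partial_av\rangle+\langle b,v\rangle\Big]=0\tag{3.4}$$
whenever the integrand is integrable. Hence
$$\mathcal L=\frac1k\Big(\sum_a\partial^2_{aa}+\partial_b\Big)$$
generates a reversible diffusion on each leaf, with Dirichlet form $\mathbb E|D\varphi|^2$. Let $P_t$ be its semigroup. It is used only in the analysis.

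### 3.2. Conventions and Gaussian tools

Fix $B\ge2$ and put $j_0=k^{11/10}$. Estimates in §§3–5 hold once $k$ exceeds a constant depending only on $B$ and the exponents named. They are uniform in $n$, the degrees and the widths. This matters because $k$ will be as small as $\sqrt{\log n}$.

- For a random variable $X$ and a number $y$, write $X\prec y$ if for all $r\ge1$ and $\kappa>0$ we have $\|X\|_r\le k^\kappa y$ for large $k$.
- For numbers $y,y'$, write $y\lessapprox y'$ if for all $\kappa>0$ we have $y\le k^\kappa y'+k^{-1/\kappa}$ for large $k$.

The relation $\prec$ respects products, sums and integrals. Splitting at $|X|=k^\kappa$ shows that
$$X\prec1,\quad |u|\lesssim1\quad\Longrightarrow\quad\|Xu\|_2\lessapprox\|u\|_2.\tag{3.5}$$

We use two standard facts about a centered Gaussian tensor $H$ of order at most 3 with bounded covariance operator; see [Ve].

**(G1)** For fixed matrices $X_l$, the norm of $H(X_1\cdot,X_2\cdot,\dots)$ is $\lesssim\sum_l\|X_l\|_{\rm F}\prod_{l'\ne l}\|X_{l'}\|$ in every $L^r$. Its Frobenius norm is $\lesssim\prod_l\|X_l\|_{\rm F}$ in every $L^r$. The first bound is Chevet's inequality, which follows from Sudakov–Fernique and Gaussian concentration.

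**(G2)** Let $\mathcal B$ be bilinear with values in a normed space, and let $H'$ be an independent copy of $H$. Then $\|\mathcal B(H,H)-\mathbb E\mathcal B(H,H)\|_r\le2\|\mathcal B(H,H')\|_r$. To see this, apply Jensen's inequality to $\mathcal B(H,H)-\mathcal B(H',H')$ and rotate $(H,H')$ by $\pi/4$.

Both are applied conditionally on $x$ and $A$.

### 3.3. Resolvent estimates

Write $|A|=(A^TA)^{1/2}$ and $A^+=A^T(AA^T)^{-1}$. For $\eta>0$ define
$$S=S_\eta=\eta^2(A^TA+\eta^2)^{-1},\quad S'=\eta^2(AA^T+\eta^2)^{-1},\quad Y=AS/\eta,\quad\tau=\tau(\eta)=\operatorname{Tr}S.$$
Then $\operatorname{Tr}S'=\tau-k$ and $Y^TY=S-S^2$. Each of $S,S',Y$ has norm at most 1 and squared Frobenius norm at most $\tau$.

**Lemma 3.1.** *For $\eta\ge0$ we have $\operatorname{Tr}(AA^T+\eta^2)^{-1}\prec 1/(k+\eta)$. For $\eta\ge k$ we have $\tau\prec\eta$ and*
$$\tau/\eta-1\prec k^{-1/2}+k/\eta+\eta\theta/\nu .$$

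*Proof.* Assume $m\ge1$, the other case being trivial. Let $S^{(i)}$ be $S$ with row $i$ of $A$ deleted, and let $\zeta_i=g_i^TS^{(i)}g_i/\tau$. By interlacing, $\tau\le\operatorname{Tr}S^{(i)}\le\tau+1$. Since $\tau\geq k$, concentration of Gaussian quadratic forms gives $\zeta_i-1\prec k^{-1/2}$.

The eigenvalues of $S^{(i)}/\operatorname{Tr}S^{(i)}$ are at most $1/k$ and sum to one. So they form a convex combination of uniform distributions on $k$-element sets. By convexity, the negative moments of $\zeta_i$ are at most those of $\chi_k^2/k$.

With $p_i=\theta_i/\nu$ and $X_\pm=\sum_ip_i\zeta_i^{\pm1}$, it follows that $X_\pm-1\prec k^{-1/2}$. The Sherman–Morrison formula gives
$$\tau-k=\sum_iS'_{ii}=\sum_i\frac{\eta^2p_i}{\eta^2p_i+\tau\zeta_i}.$$
Dropping $\eta^2p_i$ from the denominators, and separately applying Jensen's inequality, yields
$$\tau(\tau-k)\le\eta^2X_-,\qquad \eta^2\le\tau^2X_++\tau\eta^2\theta/\nu .$$
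The first inequality gives $(\tau-k)/\eta^2\le\min(X_-/k,\sqrt{X_-}/\eta)$, which proves the upper bounds. If $\tau<\eta$, the second gives $1-\tau/\eta\le|X_+-1|+\eta\theta/\nu$. The case $\eta=0$ follows by monotone convergence. ∎

For $j\ge j_0$ define the weight
$$W_j=(|A|+j_0)^{-1}+j^{-1}.$$

**Lemma 3.2.** *If $j_0\le j\le k^B$, then $|W_j^{-1/2}b|\prec\sqrt{j_0}$.*

*Proof.* We have $\partial_zK=-A^+Q(z,\cdot)K-KQ(z,\cdot)^T(A^+)^T$. Hence $b=b_1+b_2+b_3$, where
$$b_1=-A^+\sum_aQ(e_a,e_a),\quad b_2=-\sum_a\operatorname{Tr}(A^+Q_a)\,e_a,\quad b_3=-\sum_{i>m}\sigma_i^{-2}F_i\,K\partial F_i .$$
Since $\|A^+\|_{\rm F}^2\prec1/k$, (3.2) gives $|b_1|,|b_2|\prec1$. Given $A$ and the values $F_i(x)$, the vector $b_3$ is Gaussian with covariance $K\sum_{i>m}\sigma_i^{-4}F_i^2d_i/\nu$. So $|b_3|\prec1$ by (3.1).

Now $W_j^{-1}\preceq j_0+\min(|A|,j)$, and $b_2,b_3\in\ker A$. Given $A$, the Gaussian vector $\min(|A|,j)^{1/2}b_1$ has second moment at most
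$$3k\sum_{\lambda>0}\frac{\min(\lambda,j)}{\lambda^2}\le6k\int_0^j\operatorname{Tr}(AA^T+\eta^2)^{-1}d\eta\prec k,$$
where $\lambda$ runs over the nonzero singular values of $A$. ∎

Define the trilinear form $Z(u,v,z)=\langle Yu,Q(Sv,Sz)\rangle$.

**Lemma 3.3.** *Let $j_0\le j\le\eta\le J\le\min(k^B,k^{-1/10}\nu/\theta)$ and $U=(|A|+j)^{-1}+J^{-1}$. Then:*

*(a)* $\|(\partial_aS)U^{-1/2}\|\prec1$.

*(b)* $\|Z\|\prec\sqrt\eta$ *and* $\|\partial_aZ\|\prec1$.

*(c)* $\big\|\mathcal LS-\frac2\eta(S-2S^2)-\frac1k\partial_{Sb}S\big\|\prec k^{-1/20}/\eta$.

*Proof.* When $A$ moves in a direction $E$, the derivatives of $S$ and $Y$ are
$$\dot S=-\eta^{-1}(SE^TY+Y^TES),\qquad\dot Y=\eta^{-1}(S'ES-YE^TY).\tag{3.6}$$

(a) As functions of an eigenvalue $\lambda$ of $|A|$, the singular values of $S$ and $Y$ are $\lesssim\eta/(\lambda+\eta)$, and $U^{-1}\le\min(\lambda+\eta,J)$. For $X\in\{S,Y\}$ this gives $\|XU^{-1/2}\|^2\lesssim\eta$ and
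$$\|XU^{-1/2}\|_{\rm F}^2\lesssim\eta^2\sum_\lambda\frac{\min(\lambda+\eta,J)}{(\lambda+\eta)^2}\lesssim\eta^2\int_{\eta/2}^J\frac{\tau(y)}{y^2}\,dy\prec\eta^2 .$$
Apply (G1) to (3.6) with $E=Q_a$.

(b) The bound on $Z$ is (G1). By (3.3), (G1) and $\|AS\|\le\eta$, differentiating the factor $Q$ contributes $\prec\sqrt{\eta\theta/\nu}+\eta\theta/\nu\le2$ to $\partial_aZ$.

Every other term is $\pm\eta^{-1}$ times a form obtained from $Z$ by replacing one of its three matrices by $X_1EX_2$. Here $E\in\{Q_a,Q_a^T\}$ and $X_1,X_2\in\{S,S',Y,Y^T\}$. This form is quadratic in $Q$, so we use (G2).

If $E$ comes from an independent copy of $Q$, then $\|X_1EX_2\|\prec\sqrt\eta$ and $\|X_1EX_2\|_{\rm F}\prec\eta$. By (G1) the decoupled form has norm $\prec\eta$.

By (3.2), the conditional mean is a sum of three contractions of matrices of norm at most 1 and the unit vector $e_a$. The two copies of $Q$ are joined by the single matrix $X_1$. So each contraction contains at most one trace, and this trace is at most $\operatorname{Tr}S$ or $\operatorname{Tr}S'$. The mean therefore has norm $\lesssim\tau\prec\eta$.

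(c) There are three contributions to $\mathcal LS-\frac1k\partial_{Sb}S$.

*Third derivatives of $f$.* Put $E=(\partial_aQ)(e_a,\cdot)$ in (3.6). As in (b), the result has norm $\prec\eta^{-1}\sqrt{\eta\theta/\nu}\le k^{-1/20}/\eta$.

*Second variation.* By (3.6),
$$\ddot S=2\eta^{-2}\big(Y^TESE^TY-SE^TS'ES+SE^TYE^TY+Y^TEY^TES\big).$$
We must average this over $E=Q_1,\dots,Q_k$. By (3.2),
$$\frac1k\sum_a\mathbb E\,Q^i(e_a,u)Q^i(e_a,v)=\langle u,v\rangle+\frac{1+c_i}k\langle u,Kv\rangle .$$
So the conditional mean of the average is
$$2\eta^{-2}\big(\tau Y^TY-(\tau-k)S^2+O(\tau/k)\big).$$
By Lemma 3.1, this differs from $\frac2\eta(S-2S^2)$ by $\prec k^{-1/10}/\eta$.

For the fluctuation, (G2) reduces us to sums $\sum_aX_1E_aX_2E'_aX_3$, with the $X_l$ as in (b) and $E_a,E_a'$ taken from independent copies of $Q$. Write such a sum as $X_1[E_1\cdots E_k]R$, where $R$ is the vertical stack of the matrices $X_2E_a'X_3$. By (G1), $\|R\|\prec\sqrt{k\eta}$ and $\|R\|_{\rm F}\prec\sqrt k\,\eta$. By (G1) again, the sum has norm $\prec\sqrt k\,\eta$. The fluctuation of the average is therefore $\prec k^{-1/2}/\eta$.

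*The drift $b'=(1-S)b$.* We have $b'=-\eta^{-1}Y^T\sum_aQ(e_a,e_a)$, so $\partial_{b'}S$ is quadratic in $Q$. Since $YK=0$, only the $c_i$ term of (3.2) contributes to its mean, which is $O(k\varepsilon^2\eta^{-2})$. In the decoupled version, $|b'|\prec\sqrt{k/\eta}$, and (G1) gives the bound $\sqrt k/\eta$. Hence $\frac1k\|\partial_{b'}S\|\prec k^{-1/2}/\eta$. ∎

## 4. A Hardy inequality

**Theorem 4.1.** *Suppose $j=j_0$, or $j_0\le j\le\min(k^B,k^{-1/10}\nu/\theta)$. Then, uniformly over fields $u\in x^\perp$ with $|u|\le1$,*
$$\|W_j^{1/2}u\|_2\lessapprox j^{-1/2}\|u\|_2+\|Du\|_2 .$$

*Proof.* The case $j=j_0$ is immediate, since $W_{j_0}\preceq2/j_0$. We assume the inequality at $j$ and prove it at any $J$ in the allowed range with $j\le J\le k^{1/20}j$. At most $20B$ such steps are needed.

Since $W_J\preceq1$, we may assume $\|Du\|_2\le1$. Put $\mathcal N=J^{-1/2}\|u\|_2+\|Du\|_2$, and let $U$ be as in Lemma 3.3. The main task is to show
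$$\|U^{1/2}u\|_2\lessapprox\mathcal N.\tag{4.1}$$

*The test function.* Let $G_\eta=S_\eta/\eta$, so that $dG_\eta/d\eta=\eta^{-2}(S_\eta-2S_\eta^2)$. Define
$$V=\int_j^JG_\eta\log(\eta/j)\,d\eta .$$
Integrating by parts in $\eta$,
$$\int_j^J\frac{dG_\eta}{d\eta}\log\frac\eta j\,d\eta=G_J\log\frac Jj-\int_j^J(A^TA+\eta^2)^{-1}d\eta\preceq\frac{C\log k}J-cU$$
with absolute constants $C,c>0$.

The errors in Lemma 3.3(c) integrate to $\prec k^{-1/20}/j\le1/J$. Also, $\langle u,(\partial_{Sb}S)u\rangle=-2\eta^{-1}Z(u,b,u)$ by (3.6). Therefore, for some $X\prec1$,
$$\langle u,(\mathcal LV)u\rangle\le-c|U^{1/2}u|^2+\frac XJ|u|^2-\frac2k\int_j^JZ_\eta(u,b,u)\frac{\log(\eta/j)}{\eta^2}\,d\eta .\tag{4.2}$$

Apply (3.4) to the vector field representing $z\mapsto\langle u,(\partial_zV)u\rangle$. Lemma 3.3(a) gives $\|(\partial_aV)U^{-1/2}\|\prec1$, so
$$\big|\mathbb E\langle u,(\mathcal LV)u\rangle\big|=\frac2k\Big|\mathbb E\sum_a\langle\partial_au,(\partial_aV)u\rangle\Big|\lessapprox\mathcal N\,\|U^{1/2}u\|_2 .\tag{4.3}$$

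*The drift term.* We bound the last term of (4.2) using the inequality at scale $j$. Fix $\eta$ and put
$$\chi=|u|(\sqrt\eta+\|Z\|),\qquad v=Z(u,\cdot,u)/\chi,$$
with $v=0$ where $u=0$. Then $|v|\le|u|$. By Lemma 3.3(b), $|Dv|\le3|Du|+\eta^{-1/2}X'|u|$ for some $X'\prec1$. Lemma 3.2, (3.5) and the inductive hypothesis give
$$\begin{aligned}|\mathbb EZ(u,b,u)|&\le\|\chi W_j^{-1/2}b\|_2\,\|W_j^{1/2}v\|_2\\&\lessapprox\sqrt{\eta j_0}\,\|u\|_2\big(j^{-1/2}\|u\|_2+\|Du\|_2\big)\le\sqrt{\eta j_0}\,Jj^{-1/2}\mathcal N^2 .\end{aligned}$$
So the expectation of the last term of (4.2) is, in absolute value,
$$\lessapprox\frac{\sqrt{j_0}}k\cdot\frac Jj\,\mathcal N^2\le\mathcal N^2.$$
Combining this with (4.2) and (4.3) gives $\|U^{1/2}u\|_2^2\lessapprox\mathcal N^2+\mathcal N\|U^{1/2}u\|_2$. This proves (4.1).

*Joining the scales.* Comparing eigenvalues shows that $W_J\preceq C(S_jW_jS_j+U)$ and $S_j^2/j\preceq CU$. Apply the inductive hypothesis to $S_ju$, and then Lemma 3.3(a):
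$$\|W_j^{1/2}S_ju\|_2\lessapprox j^{-1/2}\|S_ju\|_2+\|D(S_ju)\|_2\lessapprox\|U^{1/2}u\|_2+\|Du\|_2 .$$
With (4.1), this gives $\|W_J^{1/2}u\|_2\lessapprox\mathcal N$. ∎

## 5. The diffusion spreads

Let $(F,x)\sim\pi_\sigma$ and $x'\sim P_t(x,\cdot)$. Put $q_p(t)=\mathbb E\langle x,x'\rangle^p$.

**Theorem 5.1.** *Fix $B\ge2$ and an integer $r\ge2$. Let $p\ge\max(2r,\theta)$ be even, and suppose $L:=\nu/p\le k^B$. Then for $k\ge k(B,r)$ and all $t>0$,*
$$q_p(t)\lesssim k^{-3r/4}+(L/t)^{2/3}.$$

*Proof.* Write $q=q_p(t)$ and $\gamma=1/(2r)$, and let $\Phi=P_t(x^{\otimes p})$. By the spectral theorem, $q(t)=\int e^{-\lambda t}d\mu(\lambda)$ for a probability measure $\mu$ on $[0,\infty)$. So $q$ is nonincreasing, and
$$\|D\Phi\|_2^2=\int\lambda e^{-2\lambda t}d\mu\le q/t .$$

Let $s=\langle x,x'\rangle$ and $y=x'-sx$. Let $\mathbb E_x$ average over $x'$, and define
$$h=\mathbb E_xs^p,\qquad\xi=\sqrt p\,\mathbb E_x[s^{p-1}y],\qquad\Xi=(p-1)\,\mathbb E_x[s^{p-2}yy^T].$$
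Since $|y|^2=1-s^2$ and $p\gamma\ge1$, we have $\sqrt p\,|s|^{p\gamma-1}|y|\lesssim1$. Jensen's inequality then gives
$$|\xi|\lesssim h^{1-\gamma},\qquad\operatorname{Tr}\Xi\lesssim h^{1-2\gamma}.\tag{5.1}$$

Computing $\mathcal L(x^{\otimes p})$ in $q'=\mathbb E\langle\Phi,\mathcal L(x^{\otimes p})\rangle$ gives
$$Lq'=-q+\frac1k\mathbb E\operatorname{Tr}(K\Xi)+\frac{\sqrt L}k\,\mathbb E\langle b,\xi\rangle .\tag{5.2}$$

Suppose that at time $t$
$$q\ge k^{-3r/4}+(L/t)^{2/3}.\tag{5.3}$$
Then $q^{-\gamma}\le k^{3/8}$ and $q^{-1/2-\gamma}\sqrt{L/t}\le1$. We claim that $Lq'\le-q/2$. By (5.1), the middle term of (5.2) is $\lesssim q^{1-2\gamma}/k\le k^{-1/4}q$.

For the last term, note that $h$ and $\xi$ are images of the symmetric tensor $\Phi$ under linear maps of norm one that depend on $x$. Differentiating these maps in the direction $e_a$ contributes $L^{-1/2}\langle\xi,e_a\rangle$ and $L^{-1/2}(\Xi e_a-he_a)$, respectively. Hence
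$$|Dh|\le|D\Phi|+\frac{|\xi|}{\sqrt{kL}},\qquad|D\xi|\le|D\Phi|+\frac{\operatorname{Tr}\Xi}{\sqrt{kL}}+\frac h{\sqrt L}.$$

Put $\chi=(h+q)^{1/2}$ and $v=\xi/\chi$. By (5.1),
$$|v|\lesssim\chi^{1-2\gamma}\lesssim1,\qquad|Dv|\lesssim\chi^{-1-2\gamma}|D\Phi|+\frac{\chi^{1-4\gamma}}{\sqrt{kL}}+\frac\chi{\sqrt L}.$$
Since $\chi^2\ge q$ and $\mathbb E\chi^2=2q$, it follows that
$$\|v\|_2\lesssim q^{1/2-\gamma},\qquad\|Dv\|_2\lesssim\frac{q^{-\gamma}}{\sqrt t}+\frac{q^{1/2-2\gamma}}{\sqrt{kL}}+\frac{q^{1/2}}{\sqrt L}.$$

Take $j=\max(j_0,k^{-1/10}L)$, which Theorem 4.1 allows because $p\ge\theta$. We have
$$|\mathbb E\langle b,\xi\rangle|\le\|\chi W_j^{-1/2}b\|_2\|W_j^{1/2}v\|_2 .$$
Apply Lemma 3.2 to the first factor and Theorem 4.1 to the second. The additive errors are negligible because $q\ge k^{-3r/4}$. Since $\sqrt{j_0}/k=k^{-9/20}$ and $\sqrt{L/j}\le k^{1/20}$, for any fixed $\kappa>0$ we get
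$$\frac{\sqrt L}k|\mathbb E\langle b,\xi\rangle|\lesssim k^{-2/5+\kappa}q\Big(q^{-\gamma}+\frac{q^{-2\gamma}}{\sqrt k}+q^{-1/2-\gamma}\sqrt{L/t}\Big)\lesssim k^{-1/40+\kappa}q .$$
This proves the claim.

Finally, suppose $q(t)\ge k^{-3r/4}+(2L/t)^{2/3}$. Then (5.3) holds throughout $[t/2,t]$, so $q(t)\le e^{-t/4L}\lesssim(L/t)^{2/3}$. ∎

## 6. Changing one width

### 6.1. The Metropolis chain

Given widths $\sigma$, consider the following chain, which is reversible for $w\,dx$. From $x$, propose $x'=(x+hG)/|x+hG|$, where $G$ is a standard Gaussian vector and $h=n^{-120}$. Accept with probability $\frac12\min(1,w(x')/w(x))$. Let $M$ be the kernel of $T=n^{480}$ steps.

**Lemma 6.1.** *(a) For any widths, let $\varphi=Mg$ with $|g|\le1$. There is $\tilde\varphi$, smooth in $x$, with $|\tilde\varphi|\le1$ and $\|\varphi-\tilde\varphi\|_2+\|\nabla\tilde\varphi\|_2\lesssim n^{-47}$.*

*(b) If the widths are $m$-admissible, $t\le n^{30}$ and $|g|\lesssim1/\varepsilon$, then*
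$$\|Mg\|_1\le\|P_tg\|_1+O(n^{-8}),\qquad\|Mg\|_2^2\le\|P_tg\|_2^2+O(n^{-8}).$$

*Proof.* (a) The chain is lazy, so by the spectral theorem its Dirichlet form at $\varphi$ is at most $1/T$.

The function $\log w$ is $\Lambda^2\varepsilon^{-2}$-Lipschitz, and a proposal moves a distance $\lesssim h|G|$. By Markov's inequality for the fourth moment, $w(x')<w(x)/2$ has probability $\lesssim h^4n^{146}$. Therefore the proposal satisfies
$$\mathbb E(\varphi(x')-\varphi(x))^2\lesssim 1/T+h^4n^{146}.$$

Let $\tilde\varphi(x)=\mathbb E_G\varphi(x')$. Its gradient is $h^{-1}\mathbb E_G[G(\varphi(x')-\varphi(x))]$. Cauchy–Schwarz gives both bounds.

(b) For $\varphi$ as in (a),
$$\|\varphi-P_t\varphi\|_2\le2\|\varphi-\tilde\varphi\|_2+\sqrt t\,\|D\tilde\varphi\|_2\lesssim n^{-32}.$$
Taking $\varphi=M\operatorname{sign}(Mg)$, so that $\|Mg\|_1=\mathbb E[\varphi g]$, gives the first bound. Taking $\varphi$ proportional to $M^2g$ gives
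$$\|Mg\|_2^2=\mathbb E[gM^2g]\le\|Mg\|_2\|P_tg\|_2+O(n^{-8}),$$
which implies the second. ∎

### 6.2. Three estimates

Put
$$k_1=\lfloor n^{1/200}\rfloor,\qquad k_0=\lceil\sqrt{\log_2n}\,\rceil,\qquad\bar\nu=\sum_{i\le n}\theta_i,\qquad\ell_i=\sqrt{d_i/\bar\nu}\in[n^{-2},1].$$
If $d_n\le k_1^2$ and $k\le k_1$, then $\bar\nu/2\le\nu\le\bar\nu$.

In the next three lemmas we fix an index $i$ and widths with $\sigma_i=\infty$. The kernels $M$ and $P_t$ and all norms refer to these widths. In particular, **the pair $(x,x')$ is independent of $F_i$**. We abbreviate $w_s(F_i(x))$ to $w_s$.

**Lemma 6.2.** *If the widths are $m$-admissible, $i>m$, $k\ge k_1$ and $s\ge\varepsilon$, then $\|Mw_s-1\|_2^2\lesssim k^{-3/2}$.*

*Proof.* Take $t=n^{30}$ and $r=3300$. Use reversibility and (2.2), and split the series at $l=r$:
$$\|P_tw_s-1\|_2^2=\sum_{l\ge1}\omega_l\alpha^{2l}q_{2d_il}(2t)\le r\,q_{2d_i}(2t)+C\varepsilon^{-1}q_{2d_ir}(2t).$$
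Apply Theorem 5.1 with $B=201$, using exponent $2$ for the first term and exponent $r$ for the second. In both cases $L\le n$. Since $\varepsilon^{-1}\lesssim k^{2400}$, the total is $\lesssim k^{-3/2}$. Now use Lemma 6.1(b). ∎

**Lemma 6.3.** *Suppose the widths are $m$-admissible, $i>m$, $k_0\le k\le k_1$ and $d_n\le k_1^2$. If $s,s'\in[k^{-3}\ell_i,k^2\ell_i]$, then $\|M(w_s-w_{s'})\|_1\lesssim k^{-3}$.*

*Proof.* Put $g=w_s-w_{s'}$, $\ell=\ell_i$, $t=k^{594}$ and $\rho=k^{299}\ell$. By Lemma 6.1(b) it suffices to bound $\|P_tg\|_1$.

*The region $|F_i(x)|>\rho$.* For $x'\sim P_t(x,\cdot)$, the spectral theorem gives $\mathbb E|x-x'|^2\le2t\,\mathbb E|Dx|^2=2t/\nu$. Gaussian regression gives
$$\mathbb E[w_s(F_i(x'))F_i(x)^2]\le s^2+d_i\,\mathbb E|x-x'|^2\lesssim\ell^2t,$$
and likewise for $s'$. So this region contributes $\lesssim\ell^2t/\rho^2=k^{-4}$.

*The region $|F_i(x)|\le\rho$.* It has probability at most $\rho$, so it contributes at most $\rho^{1/2}\|P_tg\|_2$. Let $x'\sim P_{2t}(x,\cdot)$ and $z=\langle x,x'\rangle^{2d_i}$. By (2.2),
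$$\|P_tg\|_2^2=\mathbb EH(z),\qquad H(z)=\sum_l\omega_l(\alpha^l-\alpha'^l)^2z^l .$$
We have $H(z)\le H(1)=\mathbb Eg^2\lesssim k^3/\ell$. Since $|\alpha^l-\alpha'^l|\le lk^4\ell^2$, we also have $H(z)\lesssim k^8\ell^4(1-z)^{-5/2}$.

Let $p$ be the largest even integer not exceeding $\nu k^{-132}$. Then $p\ge n^{1/3}\ge2d_n$. Theorem 5.1 with $r=420$ gives $q_p(2t)\lesssim k^{-308}$.

So outside an event of probability $\lesssim k^{-308}$ we have $\langle x,x'\rangle^p\le\frac12$, and then $1-z\gtrsim d_i/p\ge\ell^2k^{132}$. Hence
$$\|P_tg\|_2^2\lesssim\ell^{-1}(k^{-305}+k^{-322}),$$
and $\rho\|P_tg\|_2^2\lesssim k^{-6}$. ∎

The last estimate concerns widths that are already very small. It does not need admissibility.

**Lemma 6.4.** *Let $i\le n-2$ and $\sigma_i=\sigma_{n-1}=\sigma_n=\infty$. If $\beta\le1$ and $s,s'\in[\varepsilon,\beta\ell_i]$, then $\|M(w_s-w_{s'})\|_1\lesssim\beta+n^{-8}$.*

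*Proof.* Define $\nu,\partial,A,Q$ as in §3.1 with $m=n-2$. Let $u$ be the $i$th column of $A^+$. Then $\partial_uF_i=\sqrt{d_i\theta_i}/\nu$ and $\partial_uw=0$.

The squared norm of the $l$th column of $A^+$ is distributed as $(\theta_l/\nu)/\chi_3^2$. So $\mathbb E|u|^2=\theta_i/\nu$ and $\mathbb E\|A^+\|_{\rm F}^2=1$. Differentiating $A^+$ gives
$$\operatorname{div}u=-\operatorname{Tr}\big(A^+Q(u,\cdot)\big)+\sum_{a=1}^2\langle u,A^+Q(e_a,e_a)\rangle .$$
By (2.1), given $A$ and $F_i(x)$, the mean of $|\operatorname{div}u|$ is $\lesssim(1+|F_i(x)|)\,\|A^+\|_{\rm F}|u|$.

Define
$$\Psi(y)=\int_{-\infty}^y\big(s^{-1}e^{-z^2/2s^2}-s'^{-1}e^{-z^2/2s'^2}\big)dz .$$
Then $|\Psi|\lesssim1$, $\int(1+|y|)|\Psi(y)|\,dy\lesssim\beta\ell_i$, and $\|w_s-w_{s'}-\Psi'(F_i)\|_1\lesssim\beta^2$.

For $\varphi,\tilde\varphi$ as in Lemma 6.1(a), integration by parts on the sphere gives
$$\mathbb E[\tilde\varphi\,\Psi'(F_i)]=-\frac\nu{\sqrt{d_i\theta_i}}\,\mathbb E\big[\Psi(F_i)(\tilde\varphi\operatorname{div}u+\partial_u\tilde\varphi)\big].$$
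To justify this at singular points, replace $A^+$ by $A^T(AA^T+\lambda)^{-1}$ and let $\lambda\downarrow0$. Dominated convergence applies because $\|Q\|\|A^+\|^2$ is integrable.

Since $A$ is independent of $F_i(x)$, the right side is $\lesssim\beta\ell_i\sqrt{\nu/d_i}+n^{-47}\le\beta+n^{-47}$. Hence $|\mathbb E[\varphi(w_s-w_{s'})]|\lesssim\beta+n^{-8}$. The lemma follows by duality. ∎

### 6.3. Two subroutines

In both subroutines, $M$ is the kernel for the current widths with $\sigma_i$ replaced by $\infty$.

- **Select$(i,s')$.** From the current point $x$, draw independent samples $x'\sim M(x,\cdot)$. Accept each with probability $e^{-F_i(x')^2/2s'^2}$. Return the first accepted sample, or $x$ if none of the first $T$ is accepted.
- **Change$(i,s')$.** Make one move with kernel $M$, then run Select$(i,s')$.

Take densities relative to the planted measure with $\sigma_i=\infty$. Suppose the input to Select has density $Mw_{s'}$. By reversibility, the version with unlimited trials has output density exactly $w_{s'}$. It needs more than $T$ trials with probability
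$$\mathbb E\big[Mw_{s'}\,(1-Mw_{s'}/\|w_{s'}\|_\infty)^T\big]\le\|w_{s'}\|_\infty/T\le n^{-8}.\tag{6.1}$$
Consequently, Change turns the planted measure with $\sigma_i=s$ into the one with $\sigma_i=s'$, with total variation error at most
$$\|M(w_s-w_{s'})\|_1+n^{-8}.\tag{6.2}$$
For fixed $F$ these operations are Markov kernels, so their errors add.

## 7. Rejection across independent runs

**Lemma 7.1.** *Let $w$ be the weight of $n+l$ independent Kostlan polynomials on $\mathbb S$, of degrees at least $2$ and with widths at least $\varepsilon/2$, where $0\le l\le\sqrt n$. Under the unplanted law, $\mathbb E(\int w\,dx-1)^2\lesssim1/n$.*

*Proof.* The inner product $s$ of two uniform points has density $\lesssim\sqrt n(1-s^2)^{(n-2)/2}$. By (2.2), $\mathbb E(\int w\,dx)^2$ is the average over $s$ of a product of $n+l$ factors. Each factor is at most $\min((1-s^4)^{-1/2},C/\varepsilon)$.

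On $|s|\ge\frac12$, use the first bound for $n-2$ factors and the second for the rest. The contribution is $\lesssim\sqrt n\,(5/4)^{-n/2}(C/\varepsilon)^{l+2}$, which is exponentially small.

On $|s|\le\frac12$, the product is at most $1+ns^4e^{ns^2/4}$. The second summand has average $O(1/n)$. ∎

Call an algorithm a *$(\sigma,\delta)$-sampler* if, on input $F\sim\mathbb P$, it returns $x$ such that the law of $(F,x)$ is within total variation distance $\delta$ of $\pi_\sigma$.

**Lemma 7.2.** *Suppose we have a $(\sigma,\delta)$-sampler. Let $I$ be a set of at most $\sqrt n$ indices, and let $2\varepsilon\le s_i\le a_i\le1$ for $i\in I$. We also allow $s_i=\varepsilon$ when $a_i=1$. Put*
$$R=\prod_{i\in I}(1+a_i^2/s_i^2)^{1/2},\qquad\beta=\sum_{i\in I}(1-a_i^2)\min(\sigma_i^2,1)/a_i^2 .$$
*Then $\lceil nR\rceil$ calls give a $(\sigma',O(\delta+\beta+n^{-1/2}))$-sampler. Here $\sigma_i'=\sigma_i$ for $i\notin I$. For $i\in I$, $\sigma_i'$ is an explicit number in $[s_i/\sqrt2,s_i]$, equal to $s_i$ if $a_i=1$.*

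*Proof.* For $i\in I$, draw an independent Kostlan polynomial $G_i$ of degree $d_i$ and put
$$\tilde F_i=\sqrt{1-a_i^2}\,F_i+a_iG_i,\qquad\tilde G_i=a_iF_i-\sqrt{1-a_i^2}\,G_i .$$
For $i\notin I$ put $\tilde F_i=F_i$. Then $\tilde F$ and $\tilde G$ are independent Kostlan systems, and $F_i=\sqrt{1-a_i^2}\,\tilde F_i+a_i\tilde G_i$ for $i\in I$.

Run the sampler on $\tilde F$ up to $\lceil nR\rceil$ times. Accept each output $x$ with probability $\phi=\prod_{i\in I}e^{-F_i(x)^2/2s_i^2}$, and return the first one accepted.

Let $\mu$ be the law of $(\tilde F,\tilde G,x)$ in a single trial, multiplied by $R\phi$. Define $\mu^*$ in the same way, but with $(\tilde F,x)\sim\pi_\sigma$. We have
$$\mathbb E_{\tilde G}[R\phi]=\prod_{i\in I}\exp\Big(-\frac{(1-a_i^2)\tilde F_i(x)^2}{2(a_i^2+s_i^2)}\Big)\le1 .$$
So $\|\mu-\mu^*\|_1\le2\delta$, and $\mu^*$ has mass in $[1-\beta,1]$.

Let $\bar\mu$ be the normalization of $\mu^*$. Rotate each pair $(\tilde F_i,\tilde G_i)$ to diagonalize the quadratic form in its weight. This shows that $\bar\mu$ is a planted measure for $n+|I|$ independent Kostlan polynomials, with widths at least $\varepsilon/2$.

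Let $z$ be the density of the $(\tilde F,\tilde G)$-marginal of $\mu$. By Lemma 7.1,
$$\mathbb E|z-1|\lesssim\delta+\beta+n^{-1/2}.$$
With unlimited trials the output law is $\mu/z$, at $L^1$ distance $\mathbb E|z-1|$ from $\mu$. Each trial succeeds with probability $z/R$. So all $\lceil nR\rceil$ trials fail with probability at most $\mathbb Ee^{-nz}\le e^{-n/2}+2\,\mathbb E|z-1|$.

Finally, under $\bar\mu$ only the values of the polynomials at $x$ are reweighted. So its $(F,x)$-marginal is a planted measure $\pi_{\sigma'}$. Before the tilt by $\phi$, the value $F_i(x)$ has variance
$$v_i=(1-a_i^2)(1+\sigma_i^{-2})^{-1}+a_i^2\in[a_i^2,1].$$
Hence $\sigma_i'^{-2}=s_i^{-2}+v_i^{-1}-1$, which lies in $[s_i^{-2},2s_i^{-2}]$. ∎

## 8. The algorithm: proof of Theorem 3

First suppose $d_n\le k_1^2$. For $k_0\le k\le k_1$ define
$$\sigma_i^{(k)}=\begin{cases}\varepsilon,&i\le n-k,\\2k\ell_i,&n-k<i\le n-2,\\\infty,&i\ge n-1.\end{cases}$$
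Any widths with $\sigma_i=\varepsilon$ for $i\le n-k$ and $\sigma_i\ge2(k-1)\ell_i$ for $i>n-k$ are $(n-k)$-admissible, because
$$\sum_{i>n-k}\frac{d_i}{\sigma_i^2}\le\frac{k\bar\nu}{4(k-1)^2}\le\frac\nu k .$$

**Stage 1: introduce the equations.** Start from a uniform point $x_0$, with all widths infinite. For $i=1,\dots,n-2$, obtain $x_i$ from $x_{i-1}$ by Select$(i,\sigma_i^{(k_1)})$, and update the $i$th width.

Here we add relative entropies rather than total variation errors. Let $M_i$ be the kernel used at step $i$; it depends only on $F_1,\dots,F_{i-1}$. Let $w^i$ be the new weight factor and $z_i=M_iw^i$. Consider the probability measure
$$\Pi=\mathbb P(dF)\,dx_0\prod_iM_i(x_{i-1},dx_i)\,w^i(x_i).$$
With unlimited trials, the law of the algorithm's path is $\Pi/\prod_iz_i(x_{i-1})$.

Under $\Pi$, the variables $(F_1,\dots,F_i,x_{i-1})$ have density $w^1\cdots w^{i-1}z_i$. To see this, integrate out the later equations and points in decreasing order, using $\mathbb E_{F_l}w^l(x)=1$. Then integrate out the earlier points using stationarity.

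Let $\mathbb E_i$ denote expectation under the planted measure before step $i$. Since $\mathbb E_iz_i=1$, the relative entropy of $\Pi$ with respect to the algorithm's law is
$$\sum_i\mathbb E_i[z_i\log z_i]\le\sum_i\mathbb E_i(z_i-1)^2\lesssim\sum_{k>k_1}k^{-3/2}+k_1\cdot k_1^{-3/2}\lesssim k_1^{-1/2}.$$
We used Lemma 6.2 with $m=\min(i-1,n-k_1)$. By Pinsker's inequality and (6.1), Stage 1 is a $(\sigma^{(k_1)},O(k_1^{-1/4}))$-sampler.

**Stage 2: reduce the dimension.** For $k=k_1,k_1-1,\dots,k_0+1$, pass from $\sigma^{(k)}$ to $\sigma^{(k-1)}$ using Change, as follows.

1. For each $i=n-k+2,\dots,n-2$, change the width from $2k\ell_i$ to $2(k-1)\ell_i$.
2. For $i=n-k+1$, change the width to $k^{-3}\ell_i$.
3. For the same $i$, change the width to $\varepsilon$.

Lemma 6.3 applies to steps 1 and 2, and Lemma 6.4 applies to step 3. By (6.2), each of these at most $k$ changes costs $O(k^{-3})$. The total error is $\lesssim\sum_{k>k_0}k^{-2}\lesssim1/k_0$. We now have a $(\sigma^{(k_0)},O(1/k_0))$-sampler.

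**Stage 3: the remaining finite widths.** Apply Lemma 7.2 to this sampler with
$$I=\{n-k_0+1,\dots,n-2\},\qquad a_i=k_0^2\ell_i,\qquad s_i=k_0^{-2}\ell_i .$$
Here $a_i\le1$ because $\ell_i\le k_1/\sqrt n$. We have $\beta\le4/k_0$ and $R\le(2k_0^4)^{k_0}\le n$.

Next use Change to reduce each width in $I$ to $\varepsilon$. By Lemma 6.4, these changes cost $O(k_0\cdot k_0^{-2})$ in total.

**Stage 4: the last two equations.** Apply Lemma 7.2 with $I=\{n-1,n\}$, $a_i=1$ and $s_i=\varepsilon$. Here $\beta=0$ and $R\lesssim n^{24}$. The result samples $\pi_*$ with error $O(1/k_0)=O(1/\sqrt{\log n})$.

**The case $d_n>k_1^2$.** Run Stage 1 only for $i\le n-k_1$, with all new widths equal to $\varepsilon$. Its analysis is unchanged, since Lemma 6.2 does not require $d_n\le k_1^2$.

Then apply Lemma 7.2 to the last $k_1$ equations, with $a_i=1$ and $s_i=\varepsilon$. For large $n$,
$$R\le(2/\varepsilon)^{k_1}\le2^{k_1^2}\le2^{\min(n,d_n)}\le N .$$
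This samples $\pi_*$ with error $O(k_1^{-1/4})$.

**Cost.** Each call to Select or Change uses at most $T(T+1)$ Metropolis steps. In either case there are at most $Nn^{O(1)}$ calls. Evaluating a system, or drawing the auxiliary polynomials of Lemma 7.2, takes $Nn^{O(1)}$ operations. A coin of bias $e^{-y}$ is obtained by comparing $2y$ with a $\chi^2_2$ variable. Since $N\ge n$, the total is at most $N^C$ operations on every input. ∎
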